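\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Large Prime Factors of Progressions and Polynomial Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for coprime positive integers $n$ and $d$
$$
P\bigl(n(n+d)\cdots(n+(k-1)d)\bigr)\gg
k\min\left(\log X,\ \frac{(\log k)^2}{\log\log k}\right),
$$
where $P$ denotes the greatest prime factor and $X\ge k^2$ is the last term of the progression. The order $k\log X$ suggested by the $abc$ conjecture therefore holds unconditionally, and uniformly in $d$, as long as $\log X\le(\log k)^2/\log\log k$. We obtain a corresponding bound for the values of any primitive polynomial, with a constant depending only on its degree.
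\end{abstract}

\maketitle

\section{Introduction}

Let $n$ and $d$ be coprime positive integers, let $k\ge3$, and put
\begin{equation}
P(n,d,k)=P\bigl(n(n+d)\cdots(n+(k-1)d)\bigr),\qquad X=n+(k-1)d .
\end{equation}
Sylvester \cite{Sy} showed in 1892 that $P(n,d,k)>k$ whenever $n\ge d+k$. We are concerned with how much larger $P(n,d,k)$ must be when the terms are large compared with their number. The surveys \cite{ST3} and \cite{ST4} of Shorey and Tijdeman describe the work on this question.

An elementary argument of Erd\H os \cite{Er} gives
\begin{equation}\label{eq:erdos}
P(n,d,k)\gg k\log k\qquad(X\ge k^2).
\end{equation}
Following work of Langevin \cite{La}, Shorey and Tijdeman \cite{ST2} used linear forms in logarithms to prove
\begin{equation}\label{eq:ST}
P(n,d,k)\gg k\log_2X\qquad(X\ge k^2),
\end{equation}
which overtakes \eqref{eq:erdos} only when $\log X$ exceeds a power of $k$.

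More is known for $d=1$. Exponential sums, as in Jutila \cite{Ju}, are effective for $\log n$ up to a little below $(\log k)^{3/2}$. Beyond this point the best bounds recorded in \cite[Section 3.2]{ST4}, until \eqref{eq:ST} takes over, are
\begin{equation}\label{eq:shorey}
P(n,1,k)\gg k\log k\,\frac{\log_2k}{\log_3k}
\quad\text{and}\quad
P(n,1,k)\gg k\log k\left(\frac{\log_2n}{\log_2k}\right)^{1/2},
\end{equation}
due to Shorey \cite{Sh} and to Ramachandra respectively. These arguments use the fact that the terms are close together, which is no longer so when $d$ is large.

In \eqref{eq:ST} and \eqref{eq:shorey} the size of the terms enters only through a double logarithm. The $abc$ conjecture gives a single logarithm. Assuming it, Shorey and Tijdeman \cite[Theorem 8.2]{ST4} proved that
\begin{equation}\label{eq:abc}
P(n,1,k)\ge\left(\tfrac12-\varepsilon\right)k\log n
\qquad(n>k^{3/2},\ k\ge k_0(\varepsilon)).
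\end{equation}
We obtain a bound of this strength with no hypothesis and for every difference $d$, provided $X$ is not too large. Put
\begin{equation}
\cL=\cL(k)=\frac{(\log k)^2}{\log_2k}.
\end{equation}

\begin{theorem}\label{th:1}
Let $n,d$ be coprime positive integers, $k\ge3$ and $X\ge k^2$. Then
\begin{equation}\label{eq:main}
P(n,d,k)\gg k\min(\log X,\cL).
\end{equation}
If in addition $\log X\le10^{-6}\cL$, then as $k\to\infty$ we have, uniformly in $n$ and $d$,
\begin{equation}\label{eq:half}
P(n,d,k)\ge\left(\tfrac12-o(1)\right)k\log(X/k).
\end{equation}
\end{theorem}

In particular $P(n,d,k)/(k\log k)$ tends to infinity as soon as $k$ and $\log X/\log k$ do. For $X\ge\exp\cL$ we gain a factor $\log k/\log_2k$ over \eqref{eq:erdos}. To obtain the same from \eqref{eq:ST} one needs $X\ge\exp\exp(c\cL)$.

We do not reach the order $k\log X$ for all $X$. Our bound stops growing at $X=\exp\cL$, and \eqref{eq:ST} is stronger once $\log_2X$ is much larger than $\cL$. Nor do we obtain a bound $k^{1+c}$, which is expected to hold.

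\medskip

Section 2 contains the extension of Theorem 1 to polynomials. In Section 3 we explain the obstacle, which comes from high prime powers, and the origins of our method. The two results that remove this obstacle, Theorems 4 and 5, are stated in Section 4 and proved in Sections 5 to 8. Theorems 1, 2 and 3 are deduced in Section 9. We use neither exponential sums nor linear forms in logarithms, and all constants are effective.

\subsection*{Notation}
We write $\log_\nu$ for the $\nu$-fold iterated logarithm. The letter $p$ denotes a prime, $v_p$ is the $p$-adic valuation, $\theta(y)=\sum_{p\le y}\log p$, and $P(\pm1)=1$. The \emph{height} of a polynomial is the largest absolute value of its coefficients, and $\|\Phi\|$ is the sum of the absolute values of the coefficients of $\Phi$. An integer polynomial is \emph{primitive} if its coefficients have greatest common divisor $1$. For a vector $\bx$ we put $|\bx|=\max|x_l|$. Implied constants are absolute unless a subscript indicates otherwise.

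\section{An extension of Theorem 1 to polynomials}

The terms of a coprime progression are the values of a primitive linear polynomial. Our argument treats the coefficients of this polynomial as unknowns, and so it applies in every degree. The variable may also be restricted to an arbitrary set.

\begin{theorem}\label{th:2}
Let $f\in\mathbb Z[x]$ be primitive, of degree $g\ge1$ and height $\chi$. Let $\cA\subseteq\{0,1,\dots,H-1\}$ be a set of $k\ge k_0(g)$ integers containing no zero of $f$, and suppose that
\begin{equation}\label{eq:hyp}
\log\chi\ge12g\min(H/k,\ k\log k)\log H .
\end{equation}
Then
\begin{equation}\label{eq:poly}
P\Bigl(\prod_{a\in\cA}f(a)\Bigr)\gg_g
k\min\left(\frac{\log k}{\log H}\log\chi,\ \cL\right).
\end{equation}
\end{theorem}

For $H=k$, condition \eqref{eq:hyp} reads $\chi\ge k^{12g}$, and the bound is $k\min(\log\chi,\cL)$. Thus for a fixed nonconstant primitive $F\in\mathbb Z[x]$ the choice $f(x)=F(n+x)$ gives
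\begin{equation}
P\bigl(F(n)F(n+1)\cdots F(n+k-1)\bigr)\gg_F k\min(\log n,\cL)
\end{equation}
for $k\ge k_0(F)$ and $n\ge k^{13}$. Such products were studied by means of linear forms in logarithms in \cite{ST1}. As an example with a sparse set $\cA$, for large $k$ we have
\begin{equation}
P\bigl((n+1)(n+2)(n+4)\cdots(n+2^{k-1})\bigr)\gg k\cL
\qquad(\log n\ge9k^2\log k).
\end{equation}

Since $\cA$ is arbitrary, we can also count the values having only small prime factors.

\begin{theorem}\label{th:3}
Let $H\ge3$ be an integer and let $f\in\mathbb Z[x]$ be primitive, of degree $g\ge1$ and height at least $\exp\bigl((\log H)^3\bigr)$. Then
\begin{equation}
\#\{0\le a<H:\ f(a)\ne0,\ P(f(a))\le H\}\ll_g\frac{H\log_2H}{(\log H)^2}.
\end{equation}
\end{theorem}

For $f(x)=x+n$ this count arises in the work of Ramachandra, Shorey and Tijdeman on Grimm's problem, where it is estimated by linear forms in logarithms; see \cite{RST}.

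\section{Preliminary discussion}

From now on, for $f$ and $\cA$ as in Theorem 2, we write
\begin{equation}\label{eq:mu}
\mu_p=\max_{a\in\cA}v_p(f(a)).
\end{equation}
For a progression, Erd\H os's argument shows that
\begin{equation}
\sum_{p\le P(n,d,k)}\mu_p\log p\ge(k-1)\log(X/k).
\end{equation}
The trivial bound $p^{\mu_p}\le X$ now gives \eqref{eq:erdos}, whereas bounded exponents $\mu_p$ would give $P(n,d,k)\gg k\log X$. We must therefore show that high prime powers seldom divide a term. We cannot do this for an individual prime. However, the primes that matter are at most $k(\log k)^2$, so if many of them occur to a high power then many such primes lie in one short interval $[u,u+s]$.

The following analogy suggests why this helps. Suppose that $n(z)$ is a nonconstant polynomial, and that $(z+a_j)^E$ divides $n(z)+h_j$ for $J$ distinct numbers $a_j$ and some constants $h_j$. Differentiation removes the $h_j$ and shows that $\deg n>J(E-1)$. Writing our primes as $u+a_j$, we shall prove a similar statement for integers, with $u$ in place of $z$.

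For this we follow Thue's method \cite{Th}. An auxiliary function is constructed by Siegel's lemma, and its order of vanishing at $u$ is bounded by means of a Wronskian. The use of rational function identities to compare powers of neighbouring integers goes back to Halberstam and Roth \cite{HR}. The closest earlier construction known to us is that of Konyagin \cite{Ko}, who used the box principle to form divided differences with small coefficients. Van Doorn and Tang \cite{DT} recently applied his work to a related problem on consecutive integers, where the quantity $\exp(c\cL)$ also appears. We use poles of higher order, and we build the shifts $h_j$ into the linear equations. The second device allows $d$ to be as large as $n$.

\section{Two auxiliary theorems}

The first theorem concerns linear forms
\begin{equation}
L_j(\bx)=\sum_{l=1}^m\lambda_{jl}x_l\qquad(1\le j\le J)
\end{equation}
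with integer coefficients. We suppose that
\begin{equation}
|\lambda_{jl}|\le\Lambda_l,\qquad\Lambda_l\ge1,\qquad
\Lambda:=\Lambda_1\cdots\Lambda_m .
\end{equation}

\begin{theorem}\label{th:4}
Let $0<\eta\le1$ and $c=\eta/(16m^2)$. Let $u,s\ge2$ be integers with
\begin{equation}\label{eq:J}
\frac1c\le J\le c\,\frac{\log u}{\log s},
\end{equation}
and let $u_1,\dots,u_J$ be distinct integers in $[u,u+s]$. Let $w$ and $E$ be positive integers with
\begin{equation}\label{eq:E}
E>m-2+(1+\eta)\left(w+\frac{\log\Lambda}{\log u}\right).
\end{equation}
If $\bx\in\mathbb Z^m$ is such that $L_j(\bx)$ is a nonzero multiple of $u_j^E$ for every $j$, then
\begin{equation}\label{eq:concl}
\Lambda^2|\bx|\ge u^{cJw}.
\end{equation}
\end{theorem}

For the second theorem we make the choices
\begin{equation}\label{eq:param}
c_g=\frac1{64(g+1)^2},\qquad
J=\left\lfloor\frac{c_g\log k}{8\log_2k}\right\rfloor .
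\end{equation}

\begin{theorem}\label{th:5}
Let $f\in\mathbb Z[x]$ have degree $g\ge1$ and height $\chi$. Let $\cA\subseteq\{0,\dots,H-1\}$ be a set of $k\ge k_0(g)$ integers containing no zero of $f$. Let $w$ and $E$ be positive integers with
\begin{equation}\label{eq:wE}
k^{3c_gJw/4}>\chi H^{g(g+1)},\qquad
E>g-1+\frac54w+\frac56g(g+1)\frac{\log H}{\log k}.
\end{equation}
Then for $y\le k(\log k)^2$ we have
\begin{equation}\label{eq:th5}
\sum_{p\le y}\mu_p\log p\le(E-1)\theta(y)
+\frac{k}{(\log k)^2}\max_{a\in\cA}\log|f(a)| .
\end{equation}
\end{theorem}

Since $J\log k\gg_g\cL$ and $H\ge k$, the least integers $w$ and $E$ allowed by \eqref{eq:wE} satisfy
\begin{equation}\label{eq:Esize}
E\ll_g\frac{\log H}{\log k}+\frac{\log\chi}{\cL}.
\end{equation}

\section{Lemmas}

We begin with Siegel's lemma; see \cite[Lemma 2.9.1]{BG}.

\begin{lemma}\label{l:siegel}
A system of $M$ homogeneous linear equations in $N>M$ unknowns, with integer coefficients of absolute value at most $A$, where $A\ge1$, has a nonzero integer solution with entries of absolute value at most $(NA)^{M/(N-M)}$.
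\end{lemma}

The next lemma is Thue's nonvanishing argument, for $m$ polynomials instead of two. The bound is independent of the coefficients of the linear combination.

\begin{lemma}\label{l:wr}
Let $\Phi_1,\dots,\Phi_m\in\mathbb Z[z]$ have degree less than $N$, and let $\|\Phi_l\|\le K_l$ with $K_l\ge1$. If $\Phi\ne0$ is a rational linear combination of the $\Phi_l$ and $u\ge2$ is an integer, then
\begin{equation}
\ord_u\Phi\le m-1+\frac{\log\bigl(2^{2m^2N}K_1\cdots K_m\bigr)}{\log u}.
\end{equation}
\end{lemma}

\begin{proof}
We may suppose that $\Phi_1,\dots,\Phi_\rho$ form a basis of the span of the $\Phi_l$, where $1\le\rho\le m$. Their Wronskian
$$
W=\det\bigl(\Phi_l^{(i)}\bigr)_{0\le i<\rho,\ 1\le l\le\rho}
$$
is a nonzero element of $\mathbb Z[z]$. The norm is submultiplicative and $\|\Phi_l^{(i)}\|\le N^iK_l$, so
$$
\|W\|\le m!\,N^{m^2}K_1\cdots K_m\le2^{2m^2N}K_1\cdots K_m .
$$
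Let $t=\ord_uW$. Then $W=(z-u)^tW_1$ with $W_1\in\mathbb Z[z]$. The lowest nonzero coefficient of $W$ is therefore a multiple of $u^t$, and so $u^t\le\|W\|$.

On the other hand, one of the basis elements can be replaced by $\Phi$, and this multiplies $W$ by a nonzero constant. Each entry of the new column vanishes at $u$ to order at least $\ord_u\Phi-(\rho-1)$. Hence $\ord_u\Phi\le t+m-1$, and the lemma follows.
\end{proof}

We next give Erd\H os's argument \cite{Er} in a form that is uniform in $f$.

\begin{lemma}\label{l:erdos}
Let $f$ be primitive of degree $g\ge1$, and let $\cA\subseteq\{0,\dots,H-1\}$ be a set of $k$ integers containing no zero of $f$. If $P(f(a))\le y$ for all $a\in\cA$, then
\begin{equation}
\sum_{a\in\cA}\log|f(a)|\le g\sum_{p\le y}\mu_p\log p
+g\min\bigl(\log(H-1)!,\ \pi(y)k\log H\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Extend $v_p$ to an algebraic closure of $\mathbb Q_p$. By Gauss's lemma we can write
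$$
f(x)=\prod_{j=1}^g(\alpha_jx-\beta_j),\qquad
\min\bigl(v_p(\alpha_j),v_p(\beta_j)\bigr)=0 .
$$
Fix $j$ and put $t(a)=v_p(\alpha_ja-\beta_j)$. Every factor has nonnegative valuation at an integer, so $0\le t(a)\le\mu_p$ on $\cA$. If $v_p(\alpha_j)>0$, then $t(a)=0$ for all $a$. Otherwise choose $b\in\cA$ with $t(b)$ maximal. For $a\ne b$ we have
$$
v_p(a-b)=v_p\bigl(\alpha_j(a-b)\bigr)\ge\min\bigl(t(a),t(b)\bigr)=t(a).
$$
Summing over $a$ and $j$ gives
$$
\sum_{a\in\cA}v_p(f(a))\le g\mu_p+g\max_{b\in\cA}v_p(\Delta_b),
\qquad\Delta_b:=\prod_{a\in\cA,\ a\ne b}|a-b| .
$$
Now $\Delta_b$ divides $b!\,(H-1-b)!$, which divides $(H-1)!$. We also have $v_p(\Delta_b)\log p\le\log\Delta_b\le k\log H$. It remains to multiply by $\log p$ and sum over $p\le y$.
\end{proof}

\begin{lemma}\label{l:lagr}
Let $f$ have degree $g$ and height $\chi$. Then
\begin{equation}
|f(a)|\ge\frac{\chi}{(g+1)H^g}
\end{equation}
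for all but at most $g$ integers $a\in\{0,\dots,H-1\}$.
\end{lemma}

\begin{proof}
For distinct $a_0,\dots,a_g$ in this range,
$$
f(x)=\sum_{i=0}^gf(a_i)\prod_{j\ne i}\frac{x-a_j}{a_i-a_j}.
$$
Each product has height at most $\prod_{j\ne i}(1+a_j)\le H^g$. Hence $\chi\le(g+1)H^g\max_i|f(a_i)|$.
\end{proof}

\section{Construction of the auxiliary function}

In this section and the next we assume the hypotheses of Theorem 4. Put
\begin{equation}
a_j=u_j-u\in[0,s],\qquad N=Jw,\qquad D=\lfloor4cN\rfloor .
\end{equation}
By \eqref{eq:J} we have $cN\ge1$ and $\log s\le c^2\log u$. As $c\le1/16$, it follows that
\begin{equation}\label{eq:easy}
m\le N\le s^N,\qquad 2cN\le D\le N,\qquad s^7\le u^c,\qquad u\ge4(1+s).
\end{equation}
We shall also use $1+s\le s^2$ and $2(1+s)\le s^3$.

With $N$ integers $b_{jr}$ to be chosen, define
\begin{equation}
R_l(z)=\sum_{j=1}^J\sum_{r=1}^w\frac{\lambda_{jl}\,b_{jr}}{(z+a_j)^r}
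\qquad(1\le l\le m).
\end{equation}
For $0\le a\le s$ and $|z|>s$ we have
\begin{equation}\label{eq:laurent}
\frac1{(z+a)^r}=\sum_{\nu\ge r}\binom{\nu-1}{r-1}(-a)^{\nu-r}z^{-\nu},
\end{equation}
and the coefficient of $z^{-\nu}$ has absolute value at most $(1+s)^\nu$.

We require the coefficients of $z^{-1},\dots,z^{-D}$ to vanish in each $R_l$. These are $M=mD\le\eta N/(4m)$ linear equations in the $b_{jr}$, with integer coefficients of absolute value at most $\Lambda(1+s)^D$. Since $M/(N-M)\le\eta/(2m)\le1/2$, Lemma~\ref{l:siegel} gives a nonzero solution with
\begin{equation}\label{eq:B}
B:=\max|b_{jr}|\le\bigl(N\Lambda(1+s)^D\bigr)^{\eta/(2m)}
\le\Lambda^{\eta/m}s^{2N}.
\end{equation}
This choice does not depend on $\bx$. Our auxiliary function is
\begin{equation}\label{eq:G}
G(z)=\sum_{l=1}^mx_lR_l(z)
=\sum_{j=1}^J\sum_{r=1}^w\frac{L_j(\bx)\,b_{jr}}{(z+a_j)^r}.
\end{equation}
The $a_j$ are distinct, no $L_j(\bx)$ is zero, and some $b_{jr}$ is nonzero. By the uniqueness of partial fractions, $G$ is not identically zero.

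\section{The order of $G$ at $u$. Proof of Theorem 4}

We estimate $\ord_uG$ from both sides.

\begin{lemma}\label{l:upper}
We have $\ord_uG\le E-w$.
\end{lemma}

\begin{proof}
Let $Q(z)=\prod_j(z+a_j)^w$ and $\Phi_l=QR_l$. Then $\Phi_l\in\mathbb Z[z]$ has degree less than $N$, and by \eqref{eq:easy} and \eqref{eq:B},
$$
\|\Phi_l\|\le N\Lambda_lB(1+s)^N\le\Lambda_l\Lambda^{\eta/m}s^{5N}=:K_l .
$$
Consequently
$$
2^{2m^2N}K_1\cdots K_m\le\Lambda^{1+\eta}s^{7m^2N}.
$$
By \eqref{eq:J},
$$
\frac{7m^2N\log s}{\log u}\le7m^2cw\le\eta w .
$$
Since $Q(u)\ne0$, Lemma~\ref{l:wr} applied to $\Phi=QG=\sum_lx_l\Phi_l$ gives
$$
\ord_uG\le m-1+\eta w+(1+\eta)\frac{\log\Lambda}{\log u}.
$$
By \eqref{eq:E} the right-hand side is less than the integer $E-w+1$.
\end{proof}

\begin{lemma}\label{l:lower}
If $\Lambda^2|\bx|<u^{cN}$, then $\ord_uG\ge E-w+1$.
\end{lemma}

\begin{proof}
By \eqref{eq:G},
$$
\frac{G^{(i)}(u)}{i!}=\sum_{j=1}^J\sum_{r=1}^w
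\binom{-r}{i}b_{jr}\frac{L_j(\bx)}{u_j^{r+i}} .
$$
For $0\le i\le E-w$ we have $r+i\le E$, so this is an integer.

In the expansion of $G$ at infinity, the coefficient of $z^{-\nu}$ vanishes for $\nu\le D$. For $\nu>D$ it has absolute value at most $m|\bx|N\Lambda B(1+s)^\nu$, by \eqref{eq:laurent}. On the disc $|z-u|\le1$ we have $|z|\ge u/2\ge2(1+s)$. Summing the geometric series and using \eqref{eq:easy} and \eqref{eq:B}, we obtain on this disc
\begin{align*}
|G(z)|&\le m|\bx|N\Lambda B\left(\frac{2(1+s)}u\right)^D\\
&\le\Lambda^2|\bx|\,s^{7N}u^{-D}
\le\Lambda^2|\bx|\,u^{-cN}<1 .
\end{align*}
By Cauchy's inequality, $|G^{(i)}(u)/i!|<1$ for every $i$. Thus $G^{(i)}(u)=0$ for $0\le i\le E-w$.
\end{proof}

Lemmas \ref{l:upper} and \ref{l:lower} together show that $\Lambda^2|\bx|\ge u^{cN}$. This is \eqref{eq:concl}, and Theorem 4 is proved.

\section{Proof of Theorem 5}

Call a prime \emph{exceptional} if $\mu_p\ge E$. Let $s=\lceil(\log k)^5\rceil$. We claim that for every integer $u\ge k^{3/4}$ the interval $[u,u+s]$ contains fewer than $J$ exceptional primes.

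Suppose that it contains $J$ of them, say $u_1,\dots,u_J$. For each $j$ choose $h_j\in\cA$ with $u_j^E\mid f(h_j)$. Write $f(x)=\sum_{l=1}^{g+1}x_lx^{l-1}$, and take
$$
m=g+1,\qquad\eta=\tfrac14,\qquad\lambda_{jl}=h_j^{\,l-1},\qquad\Lambda_l=H^{l-1}
$$
in Theorem 4. Then
$$
c=c_g,\qquad L_j(\bx)=f(h_j)\ne0,\qquad|\bx|=\chi,\qquad\Lambda=H^{g(g+1)/2}.
$$
For large $k$ we have $J\ge1/c_g$ and $\log s\le6\log_2k$, so \eqref{eq:J} follows from \eqref{eq:param}. Also
$$
\frac{\log\Lambda}{\log u}\le\frac23g(g+1)\frac{\log H}{\log k},
$$
so \eqref{eq:E} follows from the second condition in \eqref{eq:wE}. Theorem 4 now gives
$$
\chi H^{g(g+1)}\ge u^{c_gJw}\ge k^{3c_gJw/4},
$$
contrary to the first condition in \eqref{eq:wE}. This proves the claim.

The number of exceptional primes up to $k(\log k)^2$ is therefore at most
\begin{equation}
k^{3/4}+J\left(\frac{k(\log k)^2}{s}+1\right)\le\frac{k}{(\log k)^2}
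\end{equation}
for large $k$. For these primes we use $\mu_p\log p\le\max_a\log|f(a)|$, and for all others $\mu_p\le E-1$. This gives \eqref{eq:th5}.

\section{Proofs of Theorems 1, 2 and 3}

\begin{proof}[Proof of Theorem 1]
We may assume that $k$ is large, since \eqref{eq:main} is trivial for bounded $k$. Let $y=P(n,d,k)$. We may also assume $y\le k(\log k)^2$, as otherwise both assertions hold.

Take $f(x)=n+dx$, $H=k$ and $\cA=\{0,\dots,k-1\}$. Then $f$ is primitive and $\chi\le X$. Since $n\ge1$ and $n+id\ge iX/k$ for $1\le i\le k-1$,
$$
\prod_{i=0}^{k-1}(n+id)\ge(k-1)!\,(X/k)^{k-1}.
$$
Lemma~\ref{l:erdos} therefore gives
$$
\sum_{p\le y}\mu_p\log p\ge(k-1)\log(X/k).
$$
As $X\ge k^2$, we have $\log X\le2\log(X/k)$. Hence, for any $w$ and $E$ satisfying \eqref{eq:wE}, Theorem 5 yields
\begin{equation}\label{eq:final}
(E-1)\theta(y)\ge\left(k-1-\frac{2k}{(\log k)^2}\right)\log(X/k).
\end{equation}
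By \eqref{eq:Esize} we can take $E\ll1+(\log X)/\cL$. Since $\theta(y)\ll y$,
$$
y\gg\frac{k\log X}{1+(\log X)/\cL}\gg k\min(\log X,\cL),
$$
which is \eqref{eq:main}.

Now suppose that $\log X\le10^{-6}\cL$. We have $c_1=2^{-8}$, and so
$$
\tfrac34c_1J\log k=\bigl(3\cdot2^{-21}+o(1)\bigr)\cL,
\qquad3\cdot2^{-21}>10^{-6}.
$$
Thus the first condition in \eqref{eq:wE} holds with $w=1$ for large $k$. The second then reads $E>\frac54+\frac53=\frac{35}{12}$, so we may take $E=3$. Now \eqref{eq:half} follows from \eqref{eq:final} and the prime number theorem.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $y$ denote the left-hand side of \eqref{eq:poly}. As before we may assume $y\le k(\log k)^2$, so that $\pi(y)\le2k\log k$.

From \eqref{eq:hyp} we have $\chi\ge H^{12g}$, whence $(g+1)H^g\le H^{2g}\le\chi^{1/6}$. In particular $1\le|f(a)|\le\chi^2$ on $\cA$. Lemma~\ref{l:lagr} gives, for $k\ge5g$,
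$$
\sum_{a\in\cA}\log|f(a)|\ge\tfrac56(k-g)\log\chi\ge\tfrac23k\log\chi .
$$
By \eqref{eq:hyp}, the last term in Lemma~\ref{l:erdos} is at most
$$
2gk\min(H/k,\ k\log k)\log H\le\tfrac16k\log\chi .
$$
It follows that
$$
\sum_{p\le y}\mu_p\log p\ge\frac{k\log\chi}{2g}.
$$
For $k\ge k_0(g)$, Theorem 5 now gives
$$
(E-1)\theta(y)\ge\frac{k\log\chi}{2g}-\frac{2k\log\chi}{(\log k)^2}
\ge\frac{k\log\chi}{4g}.
$$
Choosing $E$ as in \eqref{eq:Esize}, we conclude that
$$
y\gg_g k\log\chi\left(\frac{\log H}{\log k}+\frac{\log\chi}{\cL}\right)^{-1},
$$
which implies \eqref{eq:poly}.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $C$ be a large constant depending on $g$. We may assume that $H$ is large in terms of $C$ and $g$. Put
$$
k=\left\lceil\frac{CH\log_2H}{(\log H)^2}\right\rceil,
$$
and suppose that the set being counted has a subset $\cA$ of size $k$. Then
$$
12g\,\frac Hk\log H\le(\log H)^3\le\log\chi,
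$$
so \eqref{eq:hyp} holds. Since $\log k\sim\log H$, the minimum in \eqref{eq:poly} is $\cL(k)$, and $k\cL(k)\ge CH/2$. Theorem 2 gives $H\gg_gCH$, which is false if $C$ is large enough. The set therefore has fewer than $k$ elements.
\end{proof}

\begin{rema}
The limit $\cL$ in our results comes from the upper bound for $J$ in \eqref{eq:J}. The Wronskian in Lemma~\ref{l:upper} carries a factor $s^{O(Jw)}$, which must be small compared with $u^w$. Since $J\le s+1$, no choice of $s$ allows $J$ to exceed a constant multiple of $\log k/\log_2k$.
\end{rema}

\end{document}
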